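\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\gcal}{{\mathcal G}}
\newcommand{\tcal}{{\mathcal T}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\newenvironment{defin}{\medskip\noindent{\it Definition:\/} }{\medskip}

\begin{document}

\title[The Antiferroelectric Region of the Domain Wall Six-Vertex Model]
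{Local Statistics in the Antiferroelectric Region of the Six-Vertex Model with Domain Wall Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the six-vertex model on an $N\times N$ square with domain wall boundary conditions, for arbitrary weights in the antiferroelectric phase. We prove that on a central box of side proportional to $N$ the law of the height function is, up to an error vanishing in total variation, an explicit mixture of antiferroelectric Gibbs states. The mixing law is a discrete Gaussian, and its normalizing sum is the theta function in the asymptotics of the partition function. In particular, the local statistics at the center oscillate with $N$ and have no limit. The proof combines reflection positivity with an exact identity between the height of the saddle of the random surface and the number of negative particles in a discrete orthogonal polynomial ensemble.
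\end{abstract}

\maketitle

\section{Introduction}

Consider the square $[0,N]^2$. We call its integer points {\it sites} and its $N^2$ unit squares {\it cells}. The parity of a site $(i,j)$ is that of $i+j$. The cell with label $(i,j)$, $1\le i,j\le N$, has a {\it main diagonal} from $(i-1,j-1)$ to $(i,j)$ and an {\it antidiagonal} from $(i-1,j)$ to $(i,j-1)$. A configuration of the six-vertex model with domain wall boundary conditions is a {\it height function}, that is, an integer function $H$ on the sites such that
\begin{equation}\label{in1}
|H(u)-H(v)|=1\ \ \textrm{for neighboring } u,v,\qquad H(i,j)=|i-j|\ \ \textrm{on the boundary}.
\end{equation}
A cell has weight $a$ if $H$ differs at the ends of its main diagonal, weight $b$ if $H$ differs at the ends of its antidiagonal, and weight $c$ otherwise. The probability $\PP_N(H)$ is the product of these weights divided by the partition function $Z_N$. We work in the antiferroelectric phase, $c>a+b$, where after a common rescaling
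\begin{equation}\label{in2}
a=\sinh(\ga-t),\qquad b=\sinh(\ga+t),\qquad c=\sinh 2\ga,\qquad |t|<\ga .
\end{equation}
Put
\begin{equation}\label{in3}
\mu=\frac{\ga-t}{2\ga}\in(0,1),
\end{equation}
and let $\vartheta_1,\vartheta_4$ be the Jacobi theta functions with nome $q=e^{-\pi^2/(2\ga)}$,
\[
\vartheta_1(z)=2\sum_{j\ge0}(-1)^jq^{(j+1/2)^2}\sin(2j+1)z,\qquad
\vartheta_4(z)=1+2\sum_{j\ge1}(-1)^jq^{j^2}\cos 2jz .
\]
Confirming a prediction of Zinn-Justin \cite{ZJ}, Bleher and Liechty \cite{BL1} proved that
\begin{equation}\label{in4}
Z_N=C_0\,\vartheta_4(\pi\mu N)\,F^{N^2}\big(1+O(N^{-1})\big),
\end{equation}
with $C_0$ and $F$ independent of $N$. Their proof starts from the Izergin--Korepin determinant \cite{Kor}, \cite{Ize} and analyzes the polynomials orthogonal on $\Z$ with the weight
\begin{equation}\label{in5}
w(l)=e^{2tl-2\ga|l|}.
\end{equation}
In \cite{BL2} they developed this analysis for general weights on an infinite lattice, in parallel with the theory of Baik, Kriecherbauer, McLaughlin, and Miller \cite{BKMM} for finite lattices. The equilibrium measure for (\ref{in5}) has two bands separated by a saturated region, and this produces the theta function.

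In these works the orthogonal polynomials are a means of computing $Z_N$. We show that they also describe the random configuration. The saturated region forces a macroscopic antiferroelectric region at the center of the square, and the theta function is a sum over the possible heights of that region. This leads to a complete description of the local statistics near the center. To our knowledge, no local limit in an unfrozen interior region of the domain wall model was known away from the free fermion case $c^2=a^2+b^2$.

Three further lines of work are close to ours:
\begin{enumerate}
\item A central antiferroelectric region was predicted in \cite{ZJ} and observed numerically in \cite{SZ}, \cite{AR}. Bufetov \cite{Buf} has recently announced the limit shape of $H/N$ in the whole antiferroelectric phase, including an explicit flat piece; the corresponding theorem for $a=b=c$ is proved by Bufetov and Obukhov in \cite{BO}. A limit shape determines $H$ up to $o(N)$, whereas the local statistics in the flat piece change when its height changes by one. We do not use \cite{Buf}. For fluctuations at the sides of the square and at the arctic curve, see \cite{GL} and \cite{Edge}.
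\item For flat boundary conditions, the antiferroelectric Gibbs states were studied by Glazman and Peled \cite{GP} through the Baxter--Kelland--Wu coupling \cite{BKW} with the random-cluster model. The coupling has a parameter which may be taken with either sign. The idea of comparing the two signs appears in the work of Ray and Spinka \cite{RS} and in \cite{GP}, and it is essential for us.
\item The link between theta functions and discrete Gaussian filling numbers in log-gases goes back to Bonnet, David, and Eynard \cite{BDE}. Discrete Gaussian height fluctuations were established for lozenge tilings by Borot, Gorin, and Guionnet \cite{BGG}, and for periodically weighted Aztec diamonds by Berggren and Nicoletti \cite{BN}. Those are free fermion models.
\end{enumerate}

Our argument has three parts. First we prove that, in the loop representation of the model, the height of the saddle is distributed exactly as the number of negative particles in the orthogonal polynomial ensemble with weight (\ref{in5}). Next, by comparing the two signs in the coupling, we bound the probability of a narrow neck at the saddle by the probability that the node $0$ is empty. The latter is exponentially small because of saturation. Finally we use reflection positivity in the diagonals of the square to turn the absence of necks into a flat box at the center.

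Throughout, $C$ and $\ka$ are positive constants which depend only on $\ga$ and $t$ and may change from line to line. Distances and diameters in the plane are taken in the maximum norm, and distances between laws are taken in total variation.

\section{Loops and Antiferroelectric States}\label{loops}

The constructions of this section apply both to the square and to the whole plane. Let $\gcal$ be the graph whose vertices are the sites and the centers of the cells, each center being joined to the four corners of its cell. It is a square lattice rotated by $45^\circ$.

\begin{defin}
A {\it refined height function} is an integer function $h$ on the vertices of $\gcal$ such that $h(v)$ has the parity of $v$ at every site $v$, and $|h(p)-h(v)|\le1$ for every cell $p$ and every corner $v$ of $p$.
\end{defin}

In a cell $p$, the two corners with the parity of $h(p)$ have height $h(p)$, and the other two have heights $h(p)\pm1$. Thus $h$ is the same as a pair $(H,\sg)$, where $H$ is a height function and $\sg$ selects in each cell a diagonal with equal heights at its ends.

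Given $\sg$, draw in each cell the two segments which join midpoints of adjacent sides and are parallel to the selected diagonal. We call them {\it pieces}; each cuts off one corner of the cell. The pieces form disjoint simple {\it curves}, and the closed curves are called {\it loops}. A {\it cluster} is the set of vertices of $\gcal$ in one component of the complement of the curves. Clusters are connected in $\gcal$, and an edge of $\gcal$ crosses at most one curve. The function $h$ is constant on clusters and changes by one across a curve. For a loop $\Ga$, let $s(\Ga)=\pm1$ be the height just inside $\Ga$ minus the height just outside.

Set
\begin{equation}\label{lo1}
\al=\ga+t,\qquad \be=\ga-t,\qquad n=2\cosh2\ga .
\end{equation}
For either choice of sign, give a cell $p$ the weight
\begin{equation}\label{lo2}
\om^\pm_p(h)=\om_p(\sg)\exp\Big(\pm\frac\al2\sum_{v\in\,\textrm{main}}\big(h(v)-h(p)\big)\pm\frac\be2\sum_{v\in\,\textrm{anti}}\big(h(v)-h(p)\big)\Big).
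\end{equation}
Here the sums run over the ends of the two diagonals of $p$, and $\om_p(\sg)$ equals $a$ if the antidiagonal is selected and $b$ otherwise. This is a form of the coupling of \cite{BKW}.

\medskip
{\bfseries Properties of $\om_p^\pm$:}
\begin{enumerate}
\item For fixed $H$ and either sign, the sum of $\om_p^\pm$ over the possible values of $h(p)$ is the six-vertex weight of $p$. Indeed, in a cell of weight $a$ or $b$ the diagonal is forced and the exponent vanishes. In a cell of weight $c$ the sum is $ae^{\al}+be^{-\be}$ or $ae^{-\al}+be^{\be}$, and both equal $\sinh(\al+\be)=c$.
\item Map the plane linearly so that the cells become rhombi, with angle $\pi\al/(2\ga)$ at the ends of the main diagonal and $\pi\be/(2\ga)$ at the other corners. Redraw each piece as a circular arc centered at the corner it cuts off, and orient each curve with the higher side on its left. Each piece accounts for one nonzero term in the exponent in (\ref{lo2}), and this term is $\pm\ga/\pi$ times the angle through which the piece turns to the left. In particular, a loop $\Ga$ contributes the factor $e^{\pm2\ga s(\Ga)}$ to $\prod_p\om_p^\pm$.
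\item The product $\prod_p\om^\pm_p(h)$ factors into functions of the values of $h$ at single vertices. The set of refined height functions is defined by constraints along the edges of $\gcal$, and it is closed under pointwise maximum and minimum. Hence the resulting measures are Markov fields on $\gcal$, and by Holley's inequality \cite{Hol} they are stochastically increasing in the boundary values.
\end{enumerate}

Let $\LL$ be either of the two graphs formed by the sites of $\Z^2$ of one parity and the diagonals joining them. Put $y_e=nb/a$ for main diagonals and $y_e=na/b$ for antidiagonals. The free random-cluster measure $\phi_G$ on a finite subgraph $G\subset\LL$ gives a set $\xi$ of open edges a probability proportional to
\begin{equation}\label{lo3}
n^{2k(\xi)}\prod_{e\in\xi}y_e,
\end{equation}
where $k(\xi)$ is the number of connected components. The measures $\phi_G$ increase stochastically with $G$ to a translation invariant measure $\phi$ on $\LL$, see \cite{Gri}. The weights (\ref{lo3}) are the critical isoradial weights on a rectangular lattice, with cluster weight $n^2>4$. The following is therefore a case of \cite[Theorem 1.2]{DLM}; for $a=b$ it is due to \cite{DGHMT}.

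\begin{theo}\label{decay}(Duminil-Copin, Li, and Manolescu)
Under $\phi$, a given site is joined by open edges to a site at distance at least $s$ with probability at most $Ce^{-\ka s}$.
\end{theo}

\begin{defin}
Let $k\in\Z$. Sample $\xi$ from $\phi$ on the sites of parity $k+1$. Let $\sg$ select the edges of $\xi$, and in all remaining cells the other diagonal. By Theorem \ref{decay}, almost surely all curves are loops and each site is surrounded by finitely many of them. Choose independent signs $s(\Ga)$ with mean $\pm\tanh2\ga$, and let $\nu_k^\pm$ be the law of
\begin{equation}\label{lo4}
H(v)=k+\sum_{\Ga\textrm{ surrounding }v}s(\Ga).
\end{equation}
We call $\nu_k=\nu_k^+$ the {\it antiferroelectric state} of height $k$.
\end{defin}

These are the Gibbs states of \cite{GP}, although we will need only their definition. In the state $\nu_k$ the surface alternates between the heights $k$ and $k+1$, apart from small islands. Adding $2$ to $H$ turns $\nu_k$ into $\nu_{k+2}$, so that the gradient of $H$, which is the arrow configuration, has two states, distinguished by the parity of $k$.

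\section{The Saddle Height}\label{saddle}

We return to the square. The boundary values (\ref{in1}) have two {\it low corners}, $(0,0)$ and $(N,N)$, and two {\it high corners}, $(0,N)$ and $(N,0)$. Define the {\it pass height} of $H$ by
\begin{equation}\label{sa1}
M=M(H)=\max_{\pi}\,\min_{v\in\pi}H(v),
\end{equation}
where $\pi$ runs over the nearest neighbor paths of sites joining the two high corners.

Let $h=(H,\sg)$ be a refined height function satisfying (\ref{in1}). Besides loops, its curves include $2N$ {\it arcs}, which join the midpoints of the $4N$ boundary edges in pairs. An arc has {\it level} $k$ if it separates the heights $k-1$ and $k$. For $1\le k\le N$, exactly one edge on each side of the square carries the heights $k-1$ and $k$. Hence there are two arcs of level $k$. Since they are disjoint, either they cut off the two low corners or they cut off the two high corners. If they cut off the low corners, then so do the arcs of all smaller levels. Thus there is a number $m=m(\sg)\in\{0,\dots,N\}$, the {\it saddle height}, such that the arcs of levels $k\le m$ cut off the low corners and the others cut off the high corners.

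The pairing of the boundary midpoints is determined by $m$. We call a selection of diagonals $\sg$ {\it admissible} if it realizes one of these $N+1$ pairings. The arcs of an admissible $\sg$ divide the square into $2N+1$ {\it chambers}. All boundary sites of a chamber have the same prescribed height, which we call the {\it level} of the chamber. The {\it central chamber} is the one which is not cut off by any arc, and its level is $m$. The height functions compatible with $\sg$ are those given, in each chamber of level $k$, by formula (\ref{lo4}) with arbitrary signs.

We have
\begin{equation}\label{sa2}
M(H)\le m(\sg)\le M(H)+1 .
\end{equation}
Indeed, if $m<N$, then any path between the high corners crosses an arc of level $m+1$ and so visits the height $m$; if $m=N$, the first inequality is trivial. For the second, go along the boundary from $(0,N)$ to $(0,m)$, then along selected diagonals to the site $(m,0)$, which lies in the same cluster, and then along the boundary to $(N,0)$. Each diagonal step can be replaced by two lattice steps through a site of height at least $m-1$.

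By Property (1), the formula
\begin{equation}\label{sa3}
\Q^\pm(h)=Z_N^{-1}\prod_p\om_p^\pm(h)
\end{equation}
defines two probability measures, and $H$ has the law $\PP_N$ under both. In the picture of Property (2) an arc meets the boundary at right angles, so it turns toward the corner it cuts off through the angle of that corner. It therefore contributes $e^{\mp\al/2}$ at a low corner and $e^{\pm\be/2}$ at a high corner. Since $-\al m+\be(N-m)=-2\ga(m-\mu N)$, summation over the signs gives, for admissible $\sg$,
\begin{equation}\label{sa4}
\Q^\pm(\sg)=Z_N^{-1}e^{\mp2\ga(m(\sg)-\mu N)}\,W(\sg),\qquad W(\sg)=n^{\#\,\textrm{loops}}\prod_p\om_p(\sg).
\end{equation}
Given $\sg$, the signs $s(\Ga)$ are independent with mean $\pm\tanh 2\ga$.

\section{Main Results}\label{results}

Let $X=\{l_1<\dots<l_N\}\subset\Z$ be the discrete orthogonal polynomial ensemble with the weight (\ref{in5}),
\begin{equation}\label{mr1}
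\mathbf P(X)\propto\prod_{i<j}(l_j-l_i)^2\prod_{i}w(l_i),
\end{equation}
and let $\de_N=\mathbf P(0\notin X)$. Our first result holds for every $N$.

\begin{theo}\label{exact}(Exact law of the saddle height)
Under $\Q^+$, the saddle height $m$ has the law of $\#\{i:l_i<0\}$. Under $\Q^-$, it has the law of $\#\{i:l_i\le0\}$. Consequently,
\begin{equation}\label{mr2}
\Q^+(m\ne M)+\Q^-(m\ne M+1)=\de_N .
\end{equation}
\end{theo}

Define a discrete Gaussian distribution on $\Z$ by
\begin{equation}\label{mr3}
g_N(k)=\sqrt{\frac{2\ga}{\pi}}\;\frac{e^{-2\ga(k+\frac12-\mu N)^2}}{\vartheta_4(\pi\mu N)}\,.
\end{equation}
Its total mass is one by the Poisson summation formula.

\begin{theo}\label{gauss}(Asymptotics of the pass height)
For any weights (\ref{in2}),
\begin{equation}\label{mr4}
\sum_{k\in\Z}\big|\PP_N(M=k)-g_N(k)\big|\le Ce^{-\ka N}.
\end{equation}
\end{theo}

Together with (\ref{in4}), this shows that for bounded $k-\mu N$ the configurations with $M=k$ have total weight asymptotic to a constant times $F^{N^2}e^{-2\ga(k+\frac12-\mu N)^2}$. The theta function in (\ref{in4}) is thus the sum over the pass heights.

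Let $o=(N/2,N/2)$, and let $\La(r)$ be the box of points at distance at most $r$ from $o$. The next theorem is the principal result of the paper.

\begin{theo}\label{local}(Local statistics in the central region)
For any weights (\ref{in2}) there is $\ep>0$ such that the joint law of $M$ and of the restriction of $H$ to $\La(\ep N)$ satisfies
\begin{equation}\label{mr5}
\sum_{k\in\Z}\sum_{f}\Big|\PP_N\big(M=k,\ H|_{\La(\ep N)}=f\big)-g_N(k)\,\nu_k\big(H|_{\La(\ep N)}=f\big)\Big|\le Ce^{-\ka N^{1/4}},
\end{equation}
where $f$ runs over the integer functions on the sites of $\La(\ep N)$.
\end{theo}

The simplest local quantities can be evaluated in closed form.

\begin{theo}\label{onepoint}(Height and polarization in the central region)
For every site $v\in\La(\ep N)$, the law of $H(v)$ under $\PP_N$ is within $Ce^{-\ka N^{1/4}}$ of the distribution on the integers $j$ with the parity of $v$ whose weights are proportional to
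\begin{equation}\label{mr6}
e^{-\ga(j-\mu N)^2}.
\end{equation}
If $u,v\in\La(\ep N)$ are neighboring sites, with $u$ odd and $v$ even, then
\begin{equation}\label{mr7}
\E_N\big[H(u)-H(v)\big]=\frac{\vartheta_1(\pi\mu N)}{\vartheta_4(\pi\mu N)}\prod_{j=1}^\infty\tanh^2(2\ga j)+O\big(e^{-\ka N^{1/4}}\big).
\end{equation}
\end{theo}

The infinite product is Baxter's spontaneous staggered polarization \cite{Bax1}. Since $0<\mu<1$, the ratio of theta functions does not converge, and so the arrow configuration at the center has no limit in law, for any choice of antiferroelectric weights. For $a=b$ the model is the weighted enumeration of alternating sign matrices with a weight $4\cosh^2\ga>4$ for each entry $-1$, and the main term of (\ref{mr7}) has period four in $N$.

\begin{rem}
We have not tried to optimize $\ep$ or the exponent $1/4$. We expect that $\La(\ep N)$ can be replaced by the dilation of any compact set inside the inner curve of \cite{Buf}, but we do not prove this.
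\end{rem}

Theorem \ref{exact} is proved in Section \ref{det}, and $\de_N$ is estimated in Section \ref{sat}. Sections \ref{necks}--\ref{center} show that the central chamber contains a macroscopic box around $o$. The remaining theorems are deduced in Section \ref{proof}.

\section{Reduction to Discrete Orthogonal Polynomials}\label{det}

Replace the weights $a,b$ in the cell $(i,j)$ by
\[
a_{ij}=\sinh(\ga-x_i+y_j),\qquad b_{ij}=\sinh(\ga+x_i-y_j),
\]
and let
\begin{equation}\label{de1}
L_N(u;x,y)=\sum_{\sg\textrm{ admissible}}u^{m(\sg)}W(\sg),\qquad L_0=1.
\end{equation}

\begin{prop}\label{detprop}
We have
\begin{equation}\label{de2}
L_N(u;x,y)=\frac{\prod_{i,j}a_{ij}b_{ij}}{\prod_{i<j}\sinh(x_i-x_j)\sinh(y_j-y_i)}\,\det\left(\frac1{a_{ij}}+\frac u{b_{ij}}\right)_{i,j=1}^N .
\end{equation}
\end{prop}

One-parameter deformations of the Izergin--Korepin determinant of this kind occur in the work of Warnaar \cite{War} on symmetric functions, and they are closely related to the formulas of Rosengren \cite{Ros} for solid-on-solid models. We need the interpretation in terms of arcs, which we verify by the method of Korepin and Izergin.

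\begin{proof}
We first show that $L_N$ is symmetric in $y$. Let $e_1,e_2$ be adjacent generators of the Temperley--Lieb algebra with loop weight $n$, and let $R_j(s)=\sinh(2\ga-s)+\sinh(s)\,e_j$. Then
\begin{equation}\label{de3}
R_2(s')R_1(s+s')R_2(s)=R_1(s)R_2(s+s')R_1(s'),
\end{equation}
see \cite[Section 12.4]{Bax2}. Read in the direction $(1,1)$, the cell $(i,j)$ is $R(\ga-x_i+y_j)$. Attach an extra cell $R(y_j-y_{j+1})$ to the boundary midpoints of the cells $(1,j)$ and $(1,j+1)$ on the side $i=0$. By (\ref{de3}) it can be moved to the opposite side of the square. This exchanges $y_j$ and $y_{j+1}$ and preserves the total weight of each pairing of the boundary midpoints. An admissible pairing does not join two points on the same side. Hence in both positions the extra cell contributes only through its identity term, and the symmetry follows.

Next let $x_1=y_1+\ga$, so that $a_{11}=0$. The cell $(1,1)$ must then carry its main diagonal, and any compatible height function has $H(1,1)=0$. This forces $H(1,j)=H(j,1)=j-1$ for $j\ge1$, so all cells $(1,j)$ and $(i,1)$ carry main diagonals. What remains is an arbitrary admissible configuration on $[1,N]^2$, with the same saddle height and the same loops. Thus
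\begin{equation}\label{de4}
L_N=\prod_{j\ge1}b_{1j}\prod_{i\ge2}b_{i1}\cdot L_{N-1}\qquad\textrm{at}\quad x_1=y_1+\ga,
\end{equation}
where $x_1$ and $y_1$ are omitted in $L_{N-1}$. Similarly, if $x_1=y_N-\ga$, then $b_{1N}=0$ and $H(1,N-1)=N$, and all cells $(1,j)$ and $(i,N)$ carry antidiagonals. On the remaining square $H-1$ has domain wall boundary values, and the saddle height is smaller by one. Thus
\begin{equation}\label{de5}
L_N=u\prod_{j\ge1}a_{1j}\prod_{i\ge2}a_{iN}\cdot L_{N-1}\qquad\textrm{at}\quad x_1=y_N-\ga,
\end{equation}
with $x_1$ and $y_N$ omitted.

The right side of (\ref{de2}) is also symmetric in $y$. At $x_1=y_1+\ga$ only the pole $1/a_{11}$ of the determinant contributes. The factors $a_{1j}=\sinh(y_j-y_1)$ and $a_{i1}=\sinh(x_1-x_i)$ then cancel against the denominator, which gives (\ref{de4}). In the same way, at $x_1=y_N-\ga$ the pole $u/b_{1N}$ and the factors $b_{1j}=\sinh(y_N-y_j)$, $b_{iN}=\sinh(x_i-x_1)$ give (\ref{de5}).

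Both sides of (\ref{de2}) are of the form $e^{-Nx_1}$ times a polynomial in $e^{2x_1}$ of degree at most $N$. By induction and symmetry they agree at the $2N\ge N+1$ points $x_1=y_j\pm\ga$, which are distinct for generic real $y$. Hence they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
For $|s|<\ga$,
\[
\frac1{\sinh(\ga-s)}+\frac u{\sinh(\ga+s)}=2\sum_{l\in\Z}u^{\mathbf 1(l<0)}e^{(2l+1)s-\ga|2l+1|}.
\]
Insert this in (\ref{de2}), apply the Cauchy--Binet formula, and let $x_i\to t$, $y_j\to0$. Note that $e^{(2l+1)t-\ga|2l+1|}$ equals $e^{t-\ga}w(l)$ for $l\ge0$ and $e^{t+\ga}w(l)$ for $l<0$. We obtain
\[
\sum_{m(\sg)=k}W(\sg)=C_N\,e^{2\ga k}\,\mathbf P\big(\#\{i:l_i<0\}=k\big),
\]
with $C_N$ independent of $k$. By (\ref{sa4}) this is the statement about $\Q^+$.

The shift $l\mapsto l+1$ preserves the Vandermonde factor in (\ref{mr1}). It multiplies $w(l)$ by $e^{2t-2\ga}$ for $l\ge0$ and by $e^{2t+2\ga}$ for $l<0$. Therefore $\mathbf P(\#\{i:l_i\le0\}=k)$ is proportional to $e^{4\ga k}\,\mathbf P(\#\{i:l_i<0\}=k)$, and by (\ref{sa4}) it equals $\Q^-(m=k)$.

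It follows that the mean of $m$ under $\Q^-$ exceeds its mean under $\Q^+$ by $1-\de_N$. On the other hand, $M$ has the same law under both measures, and $m-M\in\{0,1\}$ by (\ref{sa2}). So the same difference equals $1-\Q^-(m=M)-\Q^+(m=M+1)$. This proves (\ref{mr2}).
\end{proof}

\section{The Saturated Region}\label{sat}

The origin lies in the saturated region of the equilibrium measure for (\ref{in5}), see \cite{ZJ}, \cite{BL1}. We need only the following manifestation of this fact, which has a direct proof.

\begin{prop}\label{hole}
We have $\de_N\le Ce^{-\ka N}$.
\end{prop}

\begin{proof}
Let $p_j$ be the orthonormal polynomials for $w$. Since $w(0)=1$, we have $\mathbf P(0\in X)=\sum_{j<N}p_j(0)^2$. By the Cauchy--Schwarz inequality, this is at least $1/\sum_lP(l)^2w(l)$ for any real polynomial $P$ of degree less than $N$ with $P(0)=1$. Hence
\begin{equation}\label{st1}
\de_N\le\sum_{l\ne0}P(l)^2w(l).
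\end{equation}
Put $\eta=\ga-|t|$, so that $w(l)\le e^{-2\eta|l|}$. Fix an integer $A\ge30/\eta$ and let $S=4A^2+1$. For an integer $d\ge1$ put $K=Ad$ and $r_s=2^sK$. We take $P=P_0P_1\cdots P_S$, where
\[
P_0(l)=\prod_{j=1}^K\Big(1-\frac{l^2}{j^2}\Big),\qquad
P_s(l)=\frac{T_{2^sd}(z_s(l))}{T_{2^sd}(z_s(0))},\qquad z_s(l)=\frac{r_s^2+K^2-2l^2}{r_s^2-K^2},
\]
and $T_j$ is the Chebyshev polynomial. Then $P(0)=1$, and $P$ vanishes at the integers with $1\le|l|\le K$.

Let $|l|>K$. Using $\log(ex)\le2\sqrt x$ for $x\ge1$, we get
\[
\log|P_0(l)|\le2K\log\frac{e|l|}K\le4\sqrt{K|l|}\le\frac{|l|}A+4A^2d .
\]
For $s\ge1$, the denominator of $P_s$ is at least $\frac12\big(\frac{2^s+1}{2^s-1}\big)^{2^sd}\ge\frac12e^{2d}\ge e^d$. The numerator is at most $1$ in absolute value if $|l|\le r_s$. If $|l|>r_s$, it is at most
\[
|2z_s(l)|^{2^sd}\le\Big(\frac{e|l|}{r_s}\Big)^{2r_s/A}\le\exp\Big(\frac4A\sqrt{r_s|l|}\Big).
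\]
The sum of the last exponents over all $s$ with $r_s<|l|$ is at most $14|l|/A$. Altogether,
\[
\log|P(l)|\le\frac{15|l|}A+4A^2d-Sd\le\frac{\eta|l|}2-d,
\]
and the sum in (\ref{st1}) is at most $Ce^{-2d}$. The degree of $P$ is at most $(2A+2^{S+2})d$, so for large $N$ we may take $d\ge\ka N$.
\end{proof}

\section{Necks}\label{necks}

A {\it chain} of length $s$ is a sequence $z_0,\dots,z_s$ of midpoints of sides of cells, any two consecutive ones belonging to a common cell. Each midpoint lies on exactly one curve. A {\it neck} is a chain which starts on an arc, ends on the other arc of the same level, and contains no point of any third arc.

\begin{lem}\label{neck}
The $\Q^+$-probability that there is a neck of length at most $s$ is at most $C^{s+1}N^2\de_N$.
\end{lem}

\begin{proof}
For a cell $p$, let $E_p$ be the event that its two pieces belong to the two arcs of one level. On $E_p$ the two corners cut off in $p$ have the same height. If we flip the diagonal of $p$, we therefore obtain another refined height function with the same $H$. The flip joins a half of one arc to a half of the other, so it changes the pairing and hence the saddle height. By (\ref{sa2}), one of the two configurations has $m=M+1$. Their weights differ by a bounded factor, and (\ref{mr2}) gives
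\begin{equation}\label{ne1}
\Q^+(E_p)\le C\,\Q^+(m=M+1)\le C\de_N .
\end{equation}

Now fix a chain of length at most $s$, together with a common cell for each consecutive pair. Suppose that it is a neck from an arc $\mathcal A$ to an arc $\mathcal A'$. Let $z_j$ be its last point on $\mathcal A$, and let $p$ be the cell of $z_j,z_{j+1}$. These two points lie on different curves, and so on different pieces of $p$. If $z_{j+1}\in\mathcal A'$, then $E_p$ holds. Otherwise $z_{j+1}$ lies on a loop, and we flip the diagonal of $p$. This merges the loop into $\mathcal A$ and leaves the pairing and the other arcs unchanged. The chain is still a neck, and $j$ has increased.

After at most $s$ flips we arrive in $E_p$ for one of the cells of the chain. By (\ref{sa4}), each flip changes the probability of $\sg$ by a bounded factor, and at most $2^s$ configurations lead to the same result. So by (\ref{ne1}) the given chain is a neck with probability at most $C^{s+1}\de_N$. There are at most $C^{s+1}N^2$ chains.
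\end{proof}

\section{The Height Function Inside a Chamber}\label{chamber}

We begin with two standard consequences of Theorem \ref{decay}.

\begin{lem}\label{mixing}
Let $B$ be a box of side at most $N$, and let $1\le s\le N$.
\begin{enumerate}
\item If $G$ contains all edges of $\LL$ within distance $s$ of $B$, then the laws of the configuration in $B$ under $\phi_G$ and $\phi$ differ by at most $CN^2e^{-\ka s}$.
\item Under $\phi$, the joint law of the configuration in $B$ and the configuration at distance more than $2s$ from $B$ is within $CN^2e^{-\ka s}$ of the product of its marginals.
\end{enumerate}
\end{lem}

\begin{proof}
We use the domain Markov property and the comparison between boundary conditions \cite{Gri}. For (1), regard the edges outside $G$ as closed under $\phi_G$, and sample the two measures in a monotone coupling. Reveal first the edges outside $G$, and then, edge by edge, the open components of their endpoints in the larger configuration. The edges which remain are separated from the rest by edges closed in both configurations, so they carry the same free measure in both. By Theorem \ref{decay} they include all edges in $B$, except with probability $CN^2e^{-\ka s}$.

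For (2), condition on the distant edges and on the open components of their endpoints. Except with probability $CN^2e^{-\ka s}$, what remains is a measure $\phi_G$ to which (1) applies.
\end{proof}

\begin{lem}\label{inside}
Condition $\Q^\pm$ on the positions of all arcs. Then:
\begin{enumerate}
\item The probability that some loop has diameter at least $s$ is at most $CN^2e^{-\ka s}$.
\item If $\La(r)$ lies in a chamber of level $k$, then the law of $H$ on $\La(r/2)$ is within $CN^2e^{-\ka r}$ of its law under $\nu_k^\pm$.
\end{enumerate}
\end{lem}

\begin{proof}
The conditioning fixes the diagonals in the cells visited by the arcs and imposes nothing on the other cells. Consider a chamber of level $k$. Let $G$ be the graph whose vertices are its sites of parity $k+1$, and whose edges are the diagonals of that parity in its unvisited cells. These sites are not on the boundary of the square. A fixed diagonal in the chamber runs alongside an arc, so it joins sites of parity $k$. Consequently the loops in the chamber are exactly the boundary curves of the components of the set $\xi$ of selected edges of $G$. By Euler's formula their number is $2k(\xi)+|\xi|$ minus the number of vertices of $G$. Comparing (\ref{sa4}) with (\ref{lo3}), we see that $\xi$ has the law $\phi_G$.

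A loop of diameter $s$ borders a component of $\xi$ of diameter at least $s-1$, and $\phi$ dominates $\phi_G$. This gives (1).

For (2), use Lemma \ref{mixing} to make $\xi$ agree on $\La(3r/4)$ with a sample of $\phi$. Except with probability $CN^2e^{-\ka r}$, the coupling succeeds and, in both configurations, every loop surrounding a site of $\La(r/2)$ has diameter less than $r/5$. These loops are then the same in both, and we give them the same signs.
\end{proof}

The next two lemmas show that $k$ can be read from the heights along a diagonal.

\begin{lem}\label{mean}
For every site $v$, the mean of $H(v)$ under $\nu_k$ lies strictly between $k$ and $k+1$.
\end{lem}

\begin{proof}
By translation we may take $k=0$. Denote the mean by $\bar H(v)$. It equals $\tanh2\ga$ times the expected number of loops around $v$, so it is finite and positive.

Let $R$ be even. The boundary of the diamond $|x|+|y|\le R$ is a cycle of $\gcal$. Let $\Q_R$ be the measure on refined height functions in this diamond with $h=0$ on the boundary cycle and with the weights $\om^+_p$, from which we omit the terms belonging to sites outside the diamond. Let $\Q_R'$ be the analogous measure in the diamond of radius $R+1$, with $h=1$ on its boundary cycle and with the weights $\om_p^-$. By Property (2) and the proof of Lemma \ref{inside}, the laws of $H$ under these measures converge to $\nu_0^+$ and $\nu_1^-$ as $R\to\infty$.

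In $\Q'_R$, replace $\om_p^-$ by $\om_p^+$ in all cells whose centers satisfy $|x|+|y|\le R$. By Property (1), the law of $H$ does not change. Every site on the cycle $|x|+|y|=R$ has a neighboring site of height $1$, and every cell on it has a corner of height $1$. Hence $h\ge0$ on this cycle. By Property (3), inside the cycle the modified measure dominates $\Q_R$. Thus $\nu_1^-$ dominates $\nu_0^+$.

If $H$ has the law $\nu_0^+$ and $e=(1,0)$, then $1-H(\cdot+e)$ has the law $\nu_1^-$. Therefore $\bar H(v)\le1-\bar H(v+e)<1$.
\end{proof}

From now on we put
\[
D=\lfloor N^{1/4}\rfloor,
\]
and we call a probability {\it negligible} if it is at most $Ce^{-\ka N^{1/4}}$. This property is preserved by taking fourth roots and by multiplying by a fixed power of $N$.

\begin{lem}\label{average}
Fix $\ep_1>0$, and let $I$ be a set of consecutive sites on a line of slope $\pm1$, with $\ep_1N\le|I|\le N$. Under $\nu_k$, the average of $H$ over $I$ lies in $(k,k+1)$ except with negligible probability. The constants may depend on $\ep_1$.
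\end{lem}

\begin{proof}
Let $H_D(v)$ be given by (\ref{lo4}), with the sum restricted to loops of diameter at most $D$. By Theorem \ref{decay}, $H_D=H$ on $I$ except with negligible probability. The variables $H_D(v)$, $v\in I$, have a common mean, which by Lemma \ref{mean} stays in a compact subinterval of $(k,k+1)$ for large $N$. Also, $|H_D(v)-k|\le D+1$, and $H_D(v)$ is determined by the diagonals and signs within distance $D+1$ of $v$.

Split $I$ into $8D$ arithmetic progressions of step $8D$. By repeated use of Lemma \ref{mixing}(2), the variables in one progression can be coupled with independent ones, up to a negligible error. By Hoeffding's inequality, the average of the independent variables falls outside $(k,k+1)$ with probability at most $2e^{-\ka N/D^3}$. A union bound over the progressions completes the proof.
\end{proof}

\section{Location of the Central Chamber}\label{center}

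\begin{prop}\label{box}
There is $\ep>0$ such that, except with negligible $\Q^+$-probability, $\La(2\ep N)$ lies in the central chamber.
\end{prop}

By Lemma \ref{neck} and Proposition \ref{hole}, we can fix $\ep_0\in(0,1/4)$ so small that, with
\[
r=\ep_0N,
\]
a neck of length at most $4r+4$ exists with probability at most $Ce^{-\ka N}$. We will prove the proposition with $2\ep=\ep_0/4$. We may assume that $N$ is large.

The two diagonals of the square are lattice lines of $\gcal$. They divide the square into four closed triangles, each bounded by a side of the square and two {\it half-diagonals}. Fix one triangle $\tcal$. The curves in $\tcal$ are determined by the values of $h$ in $\tcal$. A curve can meet a diagonal only by crossing it, at one of $O(N)$ possible points, and no curve passes through $o$.

The measure $\Q^+$ is invariant under the reflections $\rho_1,\rho_2$ in the diagonals. By Property (3), given $h$ on one diagonal, the two halves of the square are independent and their laws are mirror images of each other. So $\Q^+(E)^2\le\Q^+(E\cap\rho_iE)$ for every event $E$ determined by one closed half. This is reflection positivity in the sense of \cite{FILS}. Applying it twice, we obtain for every event $E$ determined by $h$ in $\tcal$ that
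\begin{equation}\label{ce1}
\Q^+(E)^4\le\Q^+(E^*),\qquad E^*=E\cap\rho_1E\cap\rho_2E\cap\rho_1\rho_2E .
\end{equation}

We say that a triangle is {\it flat at height $k$} if the following hold:
\begin{enumerate}
\item[(a)] on each of its two half-diagonals, the average of $H$ over the sites in $\La(r/2)$ lies in $(k,k+1)$;
\item[(b)] every path of $\gcal$ in the intersection of the triangle with $\La(r)$, on which $h\neq k$ throughout, has diameter at most $D$.
\end{enumerate}

\begin{lem}\label{flat}
Except with negligible probability, there is $k\in\{0,\dots,N\}$ such that all four triangles are flat at height $k$.
\end{lem}

\begin{proof}
One arc of each level $j$ starts on the side of the square belonging to $\tcal$. Follow it until it first meets a diagonal, and call this part of it the $j$th {\it stem}. The stems are disjoint, so there is $k=k_\tcal\in\{0,\dots,N\}$ such that the stems with $j\le k$ end on the diagonal through the low corners and the others end on the diagonal through the high corners. Call the stems $k$ and $k+1$ the {\it middle stems}; for $k=0$ or $k=N$ there is only one. Let $z$ be the midpoint on the middle stems nearest to $o$, with ties broken by a fixed rule. The {\it signature} of $\tcal$ consists of $k$, the endpoints of the middle stems, and $z$. It is determined by $h$ in $\tcal$ and takes at most $CN^5$ values.

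Fix a signature, and let $E$ be the event that $\tcal$ has this signature and is not flat at height $k$. On $E^*$ the middle stems of adjacent triangles have matching endpoints. The four stems of level $k$ thus form two complete arcs, which cut off the low corners and avoid the diagonal through the high corners. Likewise the four stems of level $k+1$ form two arcs which cut off the high corners and avoid the other diagonal. Hence $m=k$, the central chamber is bounded by the middle stems, and it contains $o$. Let $d$ be the distance from $z$ to $o$, which is a multiple of $1/2$. Every point of a curve is within distance $1/4$ of a midpoint on that curve, so $\La(d-\frac12)$ lies in the central chamber.

Suppose first that $d\le r+1$. On $E^*$, the point $z$ and its antipode $\rho_1\rho_2z$ lie on the two arcs of one level. Starting from $z$ and making steps $(\pm\frac12,\pm\frac12)$, we can decrease the distance to $o$ by $1/2$ at each step, until we reach one of the four midpoints at distance $1/2$ from $o$. Two more steps lead to the opposite one of these four, and the antipodal route leads on to $\rho_1\rho_2z$. If $d>1/2$, the intermediate points of this chain lie in $\La(d-\frac12)$, and so on loops. If $d=1/2$, the only intermediate point is a reflection of $z$, and it lies on one of the same two arcs. In both cases we have a neck of length $4d\le4r+4$. Thus $\Q^+(E^*)\le Ce^{-\ka N}$.

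Suppose now that $d>r+1$. Then on $E^*$ the box $\La(r)$ lies in a chamber of level $k$, while $\tcal$ is not flat at height $k$. Condition on any arcs for which $\La(r)$ lies in a chamber of level $k$. By Lemmas \ref{inside}(2) and \ref{average}, condition (a) fails with negligible probability. An edge of $\gcal$ which leaves an outermost loop of the chamber ends at height $k$. So a path as in (b) stays inside one loop, and by Lemma \ref{inside}(1) condition (b) also fails with negligible probability. Thus $\Q^+(E^*)$ is negligible.

We apply (\ref{ce1}) and sum over the signatures. This shows that $\tcal$ is flat at height $k_\tcal$ except with negligible probability, and by symmetry the same holds for each triangle. Adjacent triangles share a half-diagonal, so by (a) their heights coincide.
\end{proof}

An arc could still approach the center through a narrow channel along a diagonal. We exclude this by blocking the channels.

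\begin{lem}\label{noarc}
The probability that an arc meets $\La(r/4)$ is negligible.
\end{lem}

\begin{proof}
Fix $k$, and let $B_k$ be the event that all four triangles are flat at height $k$ and some arc meets $\La(r/4)$. By Lemma \ref{flat} it suffices to show that $\Q^+(B_k)\le Ce^{-\ka N}$. Call a path of $\gcal$ {\it bad} if $h\ne k$ on all of it.

Let $h\in B_k$. Condition (b) has two consequences. First, a bad path in $\La(r)$ of diameter greater than $D$ stays within distance $D$ of the diagonals, since otherwise a portion of it of diameter greater than $D$ would lie in one triangle. Second,
\begin{equation}\label{ce2}
|h-k|\le2D+1\qquad\textrm{in }\La(r),
\end{equation}
since from any vertex there is a path of $2D+1$ steps and diameter $D+\frac12$ which stays in its triangle and in $\La(r)$.

Across each half-diagonal draw a perpendicular segment through sites of parity $k$. Let it meet the half-diagonal at a distance between $r/2$ and $r/2+1$ from $o$, and let it end on each side at a site whose distance from the diagonal is between $2D$ and $2D+1$. Let $\Pi$ be the set of vertices of $\gcal$ on these four segments. For a site $v$, let $\psi(v)$ be the least number of nearest neighbor steps from $v$ to a site of $\Pi$. For a cell $p$, let $\psi(p)$ be the largest value of $\psi$ at its corners minus one. Then $\psi\ge0$, $\psi=0$ on $\Pi$, and $k\pm\psi$ are refined height functions. Define
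\[
h'=\max\big(k-\psi,\ \min(h,\,k+\psi)\big)\quad\textrm{in }\La(r),\qquad h'=h\quad\textrm{elsewhere}.
\]
By (\ref{ce2}), $h'$ differs from $h$ only within distance $2D+2$ of $\Pi$. By Property (3), it is a refined height function, and it satisfies (\ref{in1}). The changes are confined to a fixed set of $O(D^2)$ vertices, and the weights $\om_p^+$ are bounded above and below. Hence $\Q^+(h)\le e^{CD^2}\Q^+(h')$, and each $h'$ arises from at most $e^{CD^2}$ functions $h$.

A bad path for $h'$ is bad for $h$, and it avoids $\Pi$. By the first consequence of (b), it cannot join $\La(r/3)$ to the boundary of the square. Now take an arc of $h$ which meets $\La(r/4)$. One of the two clusters along it has a height different from $k$. This cluster reaches the boundary of the square, so it contains a path in $\La(r/3)$ of diameter at least $r/13$. The heights on that path are the same for $h'$. The path therefore lies in a cluster of $h'$ which does not reach the boundary, and such a cluster is surrounded by a loop. Thus $h'$ has a loop of diameter at least $r/13$. By Lemma \ref{inside}(1),
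\[
\Q^+(B_k)\le e^{CD^2}\cdot CN^2e^{-\ka r}\le Ce^{-\ka N}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{box}]
Suppose that no arc meets $\La(r/4)$, and that the chamber containing this box is not the central one. Then some arc separates $o$ from three corners of the square, and so it crosses three half-diagonals. A portion of this arc lies in one triangle and joins its two half-diagonals, at points $y$ and $y'$ outside $\La(r/4)$.

For given $y,y'$, let $E$ be the event that a portion of a curve joins them within that triangle. On $E^*$ the four portions close up into a loop of diameter at least $r/2$. By (\ref{ce1}) and Lemma \ref{inside}(1), $\Q^+(E)\le Ce^{-\ka N}$. Summing over the $O(N^2)$ pairs $y,y'$ and using Lemma \ref{noarc}, we obtain the proposition.
\end{proof}

\section{Proof of Theorems \ref{gauss}--\ref{onepoint}}\label{proof}

Put $p^\pm(k)=\Q^\pm(m=k)$ for $k\in\Z$. By Theorem \ref{exact},
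\begin{equation}\label{pr1}
\sum_k|p^+(k)-p^-(k+1)|\le2\de_N .
\end{equation}
By (\ref{sa4}) and (\ref{mr3}),
\[
p^-(k+1)=e^{4\ga(k+1-\mu N)}p^+(k+1),\qquad g_N(k)=e^{4\ga(k+1-\mu N)}g_N(k+1).
\]
In terms of $f=p^+/g_N$, inequality (\ref{pr1}) therefore reads
\[
\sum_kg_N(k)\,|f(k+1)-f(k)|\le2\de_N .
\]
Let $k_0=\lfloor\mu N\rfloor$. We have $\sum_{j>k}g_N(j)\le Cg_N(k)$ for $k\ge k_0$, and $\sum_{j\le k}g_N(j)\le Cg_N(k)$ for $k<k_0$. Writing $f(j)-f(k_0)$ as a telescoping sum, we get $\sum_jg_N(j)|f(j)-f(k_0)|\le C\de_N$. Since $p^+$ and $g_N$ both have mass one, $|f(k_0)-1|\le C\de_N$, and hence
\begin{equation}\label{pr2}
\sum_k|p^+(k)-g_N(k)|\le C\de_N .
\end{equation}
By (\ref{mr2}), $M=m$ except with $\Q^+$-probability at most $\de_N$. Theorem \ref{gauss} now follows from Proposition \ref{hole}.

Next, sample the arcs under $\Q^+$. They determine $m$, whose law is given by (\ref{pr2}). By Proposition \ref{box}, except with negligible probability $\La(2\ep N)$ lies in a chamber of level $m$. In that case, by Lemma \ref{inside}(2), the conditional law of $H$ on $\La(\ep N)$ is within $Ce^{-\ka N}$ of $\nu_m$. Replacing $m$ by $M$ as before, we obtain Theorem \ref{local}.

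For Theorem \ref{onepoint} we need the law of a single height in the state $\nu_0$. We claim that
\begin{equation}\label{pr3}
\nu_0\big(H(v)=j\big)=\frac{e^{-2\ga(j-\frac12)^2}}{\sum_{i\ge0}e^{-2\ga(i+\frac12)^2}}\qquad\textrm{for $j$ with the parity of $v$.}
\end{equation}
This contains Baxter's formula for the polarization, which was recently proved for $a=b$ in \cite{Pol}. We include a short derivation because we need all weights (\ref{in2}).

We first show that $\nu_0^+=\nu_1^-$. Take an even $k$ with $|k-\mu N|\le1$, so that $g_N(k)$ and $g_N(k+1)$ are bounded below. By (\ref{mr2}), the laws of $H$ under $\Q^+(\,\cdot\mid m=k)$ and $\Q^-(\,\cdot\mid m=k+1)$ are both within $o(1)$ of $\PP_N(\,\cdot\mid M=k)$. By (\ref{sa4}), the conditional law of $\sg$ given $m$ is the same for the two signs. So by Proposition \ref{box} and (\ref{pr2}), under both conditioned measures $\La(2\ep N)$ lies in the central chamber with probability tending to one. By Lemma \ref{inside}(2), $\nu_k^+$ and $\nu_{k+1}^-$ are then within $o(1)$ of each other on $\La(\ep N)$. Subtracting $k$, translating an even site near $o$ to the origin, and letting $N\to\infty$, we get $\nu_0^+=\nu_1^-$.

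Denote the left side of (\ref{pr3}) by $P(j)$. Reversing all signs in (\ref{lo4}), first for $\nu_0^+$ and then for $\nu_1^-$, gives
\[
P(-j)=e^{-4\ga j}P(j),\qquad P(1+j)=e^{-4\ga j}P(1-j).
\]
Thus $P(j)e^{2\ga(j-\frac12)^2}$ is invariant under $j\mapsto-j$ and $j\mapsto2-j$, so it is constant on a parity class. This proves (\ref{pr3}).

By Theorem \ref{local} and (\ref{pr3}), up to a negligible error the law of $H(v)$ under $\PP_N$ gives an integer $j$ with the parity of $v$ a weight proportional to
\[
\sum_{k}e^{-2\ga(k+\frac12-\mu N)^2-2\ga(j-k-\frac12)^2}
=e^{-\ga(j-\mu N)^2}\sum_ke^{-\ga(2k+1-j-\mu N)^2}.
\]
The last sum depends only on the parity of $j$, which proves (\ref{mr6}).

Finally, let $u$ be odd and $v$ even. By (\ref{pr3}), the mean of $H(u)-H(v)$ under $\nu_k$ is $(-1)^k$ times
\[
\frac{\sum_{i\ge0}(-1)^i(2i+1)x^{i(i+1)/2}}{\sum_{i\ge0}x^{i(i+1)/2}}
=\frac{\prod_{j\ge1}(1-x^j)^3}{\prod_{j\ge1}(1-x^j)(1+x^j)^2}=\prod_{j\ge1}\tanh^2(2\ga j),
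\]
where $x=e^{-4\ga}$ and we have used the classical identities of Jacobi and Gauss. By the Poisson summation formula,
\[
\sum_k(-1)^kg_N(k)=\frac{\vartheta_1(\pi\mu N)}{\vartheta_4(\pi\mu N)}\,.
\]
Since $|H(u)-H(v)|=1$ for neighboring sites, Theorem \ref{local} gives (\ref{mr7}). This completes the proof of Theorem \ref{onepoint}.

\end{document}
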